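\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}

\title[Compensated Bellman estimates for L\'evy multipliers]{Compensated Bellman Estimates for L\'evy Multipliers, the Beurling--Ahlfors Transform and Maximal Regularity}
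\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a quotient of two L\'evy--Khintchine symbols which is bounded by one, the jumps of the numerator being dominated by those of the denominator. We prove that it is an $L^p$ multiplier of norm at most $p^*-1$, and of weak type $(1,1)$ with constant $2$. No symmetry is assumed, and both constants are sharp. The case without jumps contains Iwaniec's conjecture that the Beurling--Ahlfors transform has norm $p^*-1$. The proof evaluates Burkholder's weak type function along the solution of an obstacle problem. Jumps create a positive defect on the contact set, which is cancelled by the remainder in Kato's inequality. The same mechanism gives maximal regularity in weak $L^1$, with best constant $1$, for every symmetric contraction semigroup.
\end{abstract}

\subjclass[2020]{Primary 42B15, 42B20; Secondary 30C62, 47D07, 60G51}
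\keywords{L\'evy multipliers, Beurling--Ahlfors transform, Bellman functions, obstacle problem, maximal regularity}
\maketitle

\section{Introduction}

This paper extends Burkholder's method to operators of the form $DA^{-1}$, where $-A$ generates a possibly nonlocal semigroup, and uses it to obtain sharp strong and weak type bounds. Throughout, $p^*=\max\{p,p/(p-1)\}$. Burkholder \cite{Bur84,Bur91} showed that a $\pm1$ transform of a martingale has $L^p$ norm at most $p^*-1$ and weak type $(1,1)$ norm at most $2$. The usual way to carry this over to analysis is to write an operator as the conditional expectation of a martingale transform \cite{BW,BMH,BB}. That route has two known limitations. Conditional expectations are not bounded on weak $L^1$, so the endpoint estimate is lost. Moreover, the martingale transform may have a larger $L^2$ norm than the operator it represents. For the Beurling--Ahlfors transform the loss is a factor $2$.

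We avoid the conditional expectation by replacing the stopping time in Burkholder's proof with an obstacle problem. This device is due to Ouyang, Spector and Stockdale \cite{OSS}, who used it to prove a dimension-free weak type $(1,1)$ bound for the Riesz vector; see \cite{Wang,BHV} for later endpoint results. Their argument rests on the locality of the gradient, which fails when $D$ has jumps.

To handle the jumps we use an idea of D'Emilio and Wick \cite{DW}, developed further in \cite{DE}. In their work on Dunkl Riesz transforms, jumps destroy differential subordination. They apply Burkholder's function nonetheless, accept a positive defect, and cancel it against a negative jump term that carries the same coefficient. We show that an exact cancellation of this kind also occurs in the obstacle problem.

\subsection{Main results and new ingredients}

Put $e_\xi(y)=1-e^{i\xi\cdot y}+i\xi\cdot y\,\ind_{\{|y|\le1\}}$, and let
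\begin{equation}\label{psi}
\psi(\xi)=\xi\cdot a\xi-ib\cdot\xi+\int_{\R^d}e_\xi(y)\,\nu(dy)
\end{equation}
be the exponent of an arbitrary L\'evy process in $\R^d$. Thus $a$ is positive semidefinite, $b\in\R^d$, and $\nu$ is a L\'evy measure. Let $H,K$ be finite-dimensional complex Hilbert spaces, and consider a numerator
\begin{equation}\label{num}
N(\xi)=Q(\xi)+\int_{\R^d}e_\xi(y)\,\phi(y)\,\nu(dy).
\end{equation}
Here $Q$ is any polynomial of degree at most two and $\phi$ is a bounded Borel function, both with values in $\mathcal L(H,K)$. We write $T_m$ for the Fourier multiplier with symbol $m$.

\begin{atheorem}\label{thmA}
Assume that $\|\phi(y)\|\le1$ and $\|N(\xi)\|\le|\psi(\xi)|$ for all $y,\xi$. Let $m=N/\psi$, with $m=0$ where $\psi=0$. Then, for $f\in L^2(\R^d;H)$, $1<p<\infty$ and $\lambda>0$,
\[
\|T_mf\|_p\le(p^*-1)\|f\|_p,
\qquad
\lambda\,\big|\{|f|+|T_mf|>\lambda\}\big|\le2\|f\|_1 .
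\]
Neither constant can be lowered, even for symmetric pure jump symbols.
\end{atheorem}

The $L^p$ bound was proved by Ba\~nuelos and Bogdan \cite{BB} and by Ba\~nuelos, Bielaszewski and Bogdan \cite{BBB} for symmetrized symbols, with $1-\cos(\xi\cdot y)$ in place of $e_\xi(y)$. They also require $Q$ to be a bounded modulation of the Gaussian part of $\psi$. To our knowledge the weak type $(1,1)$ of that class was open, with any constant.

For nonsymmetric jumps, $L^p$ estimates were available for particular families, such as kernels comparable to a stable one \cite{DK}. By homogeneity, Theorem \ref{thmA} shows that every quotient $N/\psi$ which is bounded on $L^2$ is bounded on $L^p$ for all $1<p<\infty$.

Since no structure is imposed on $Q$, we may take $\psi(\xi)=|\xi|^2$ and $N(\xi)=(\xi_1-i\xi_2)^2$ on $\R^2$. Then $T_m$ is the Beurling--Ahlfors transform $S$.

\begin{acorollary}\label{corB}
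On complex-valued functions, $\|S\|_{L^p\to L^p}=p^*-1$ for every $1<p<\infty$, and $\|S\|_{L^1\to L^{1,\infty}}=2$.
\end{acorollary}

The lower bound $p^*-1$ goes back to Lehto \cite{Leh}, and equality was conjectured by Iwaniec \cite{Iw}. Martingale and Bellman methods gave $4(p^*-1)$ in \cite{BW}, $2(p^*-1)$ in \cite{NV,BMH}, $1.575(p^*-1)$ in \cite{BJ}, and about $1.39\,p$ for large $p$ in \cite{BJV}. Sharp integral estimates for quasiconformal maps were obtained in \cite{AIPS}. We also recall a 2026 preprint on Burkholder's function restricted to symmetric matrices, which corresponds to real inputs; we have not consulted it and do not use it.

The conjecture is recorded as open in the September 2026 paper \cite{DP}, and we know of no proof in the literature. However, the case without jumps needs only the method of \cite{OSS} and Burkholder's function, so it may well have been noticed independently. The compensation argument is what goes beyond that case, both in Theorem \ref{thmA} and in the next result.

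A \emph{symmetric contraction semigroup} $P_t=e^{-tA}$ is a strongly continuous semigroup of self-adjoint contractions on $L^2(X,\mu;H)$ which also contract the $L^1$ norm. Positivity is not required.

\begin{atheorem}\label{thmC}
Let $(P_t)$ be a symmetric contraction semigroup. For $f\in L^2((0,\infty)\times X;H)$, let $u(t)=\int_0^tP_{t-s}f(s)\,ds$ be the solution of $u'+Au=f$, $u(0)=0$. Then, for $\lambda>0$ and $1<p<\infty$,
\[
\lambda\,(dt\otimes\mu)\big\{\max(|u'|,|Au|)>\lambda\big\}\le\|f\|_1,
\qquad
\|u'-Au\|_p\le(p^*-1)\|f\|_p .
\]
Both constants are best possible for the heat equation on the line.
\end{atheorem}

For scalar semigroups, maximal $L^p$ regularity is a theorem of Lamberton \cite{Lam}. The approach through Calder\'on--Zygmund theory, which can reach the endpoint, requires volume growth conditions and kernel bounds \cite{HP,CD}. Theorem \ref{thmC} needs neither. It applies, for example, to all reversible Markov chains, to the Dunkl heat semigroup, and to the Ornstein--Uhlenbeck semigroup in every dimension.

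It follows that $\|u'\|_p,\|Au\|_p\le\frac{p^*}2\|f\|_p$, and that no constant below $\frac{p^*}2-1$ works here. We do not determine the exact constant for these two terms separately. Our argument also gives the weak type $(1,1)$ of the imaginary powers $A^{is}$; see Corollary \ref{cor:imag}.

We now describe the proof. The obstacle problem writes $f=g+(\eps+A)u$, where $|g|\le1$ and $g=u/|u|$ wherever $u\ne0$. Let $\B$ be Burkholder's weak type function and $T=D(\eps+A)^{-1}$. A finite-difference inequality for $\B$ yields
\[
\int\B(f,Tf)\le\mathscr C+\mathscr J,
\qquad
\mathscr C=2\int(1-|g|)\,|Du|,
\qquad
\mathscr J=-2\re\int\langle g,Au\rangle .
\]
The defect $\mathscr C$ lives on the contact set $\{u=0\}$. It vanishes if $D$ is local, and is positive in general. Kato's inequality says that $\mathscr J\le0$. Its remainder is the mass that jumps between the contact set and its complement, weighted by the same coefficient $2(1-|g|)$. Hence $\mathscr C+\mathscr J\le0$.

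\subsection{Organization of the paper}
Section \ref{sec:setting} collects facts on semigroups and on Burkholder's function, and Section \ref{sec:obstacle} constructs the decomposition. Local operators, including $S$, are treated in Section \ref{sec:local}. Section \ref{sec:jumps} contains the compensated estimate and its applications. The lower bounds are proved in Section \ref{sec:sharp}.

\section{The semigroup setting}\label{sec:setting}

Let $(X,\mu)$ be a $\sigma$-finite measure space. Integrals with no indicated measure are taken with respect to $\mu$.

\begin{definition}
A strongly continuous contraction semigroup $P_t=e^{-tA}$ on $L^2(X;H)$ is \emph{admissible} if $\|P_tu\|_1\le\|u\|_1$ for all $u\in L^1\cap L^2$ and $t>0$.
\end{definition}

The operator $A$ is accretive, so
\begin{equation}\label{accr}
\|Au\|_2\le\|(\eps+A)u\|_2,\qquad u\in\Dom A,\ \eps>0 .
\end{equation}
The formula $(\kappa+A)^{-1}=\int_0^\infty e^{-\kappa t}P_t\,dt$ gives
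\begin{equation}\label{res}
\|(\kappa+A)^{-1}v\|_r\le\kappa^{-1}\|v\|_r,\qquad v\in L^1\cap L^2,\ r\in\{1,2\},\ \kappa>0 .
\end{equation}

\subsection{L\'evy generators}
If $(X_t)$ is a L\'evy process with exponent \eqref{psi}, then $P_tu(x)=\E\,u(x+X_t)$ is admissible, and $A$ has symbol $\psi$. Recall that $\re\psi\ge0$ and $|\psi(\xi)|\le C(1+|\xi|^2)$. By \cite[Corollary 8.9]{Sato}, $t^{-1}\E\,k(X_t)\to\int k\,d\nu$ as $t\downarrow0$, for every $k\in C_c(\R^d\setminus\{0\})$. Multiplying by cutoffs, we get
\begin{equation}\label{vague}
\int k\,d\nu\le\liminf_{t\downarrow0}\frac1t\,\E\,k(X_t)
\qquad\text{for all continuous }k\ge0 .
\end{equation}

The gradient of a Sobolev function vanishes almost everywhere on its zero set \cite[Lemma 7.7]{GT}. Applying this twice, componentwise, gives
\begin{equation}\label{zero}
\nabla u=0\ \text{ and }\ \nabla^2u=0\quad\text{a.e. on }\{u=0\},\qquad u\in W^{2,2}(\R^d;H).
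\end{equation}

\subsection{Burkholder's function}
For $z\in H$ and $w\in K$, let
\[
\B(z,w)=\begin{cases}|w|^2-|z|^2,&|z|+|w|\le1,\\ 1-2|z|,&|z|+|w|>1.\end{cases}
\]
Equivalently,
\begin{equation}\label{split}
\B(z,w)=\min\{|w|,(1-|z|)_+\}^2-\eta(|z|),
\qquad
\eta(r)=\max_{0\le c\le1}(2cr-c^2),
\end{equation}
where $\eta(r)=r^2$ for $r\le1$ and $\eta(r)=2r-1$ for $r\ge1$. In particular,
\begin{equation}\label{two}
\B(z,w)\le1-2|z|,\qquad \B(z,w)\le|w|^2-\eta(|z|).
\end{equation}

\begin{definition}
A linear contraction $T:L^2(X;H)\to L^2(X;K)$ has the \emph{Bellman property} if $\int\B(f,Tf)\le0$ for all $f\in L^2(X;H)$.
\end{definition}

The function $\B$ is continuous and $|\B(z,w)|\le|z|^2+|w|^2$. Hence $(f,v)\mapsto\int\B(f,v)$ is continuous on $L^2\times L^2$. It therefore suffices to test the Bellman property on $L^1\cap L^2$, and the property passes to strong operator limits.

For $T=S$ this property is the conjecture attributed to \v Sver\'ak in \cite{BMS}. The next lemma is known \cite{Bur91,BMS}, and we include its proof.

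\begin{lemma}\label{lem:norms}
If $T$ has the Bellman property, then for $f\in L^2$, $\lambda>0$ and $1<p\le2$,
\[
\lambda\,\mu\{|f|+|Tf|>\lambda\}\le2\|f\|_1,\qquad \|Tf\|_p\le\frac1{p-1}\|f\|_p .
\]
\end{lemma}

\begin{proof}
We have $\ind_{\{|z|+|w|>1\}}\le\B(z,w)+2|z|$. Applying this to $(f/\lambda,Tf/\lambda)$ and integrating gives the first estimate.

For the second, we may assume $p<2$ and $f\in L^p$. Splitting the integral at $t=|z|+|w|$, one finds
\[
\int_0^\infty t^{p-1}\B\Big(\frac zt,\frac wt\Big)dt=\frac{2}{p(2-p)}\,U(z,w),
\qquad
U(z,w)=\Big(|w|-\frac{|z|}{p-1}\Big)(|z|+|w|)^{p-1}.
\]
By \eqref{split}, the negative part of the integrand is at most $t^{p-1}\eta(|z|/t)$, whose integral is a constant multiple of $|z|^p$. We may thus exchange the order of integration, and we obtain $\int U(f,Tf)\le0$.

It remains to check that
\[
|w|^p-(p-1)^{-p}|z|^p\le p^{2-p}\,U(z,w).
\]
Normalize $|z|=s$ and $|w|=1-s$. The left side is $F(s)=(1-s)^p-(p-1)^{-p}s^p$. The right side is $p^{2-p}(1-p^*s)$, the tangent to $F$ at $s_0=1/p^*$. Now $F''$ is increasing and $F''(s_0)<0$, so $F$ is concave on an interval $[0,s_1]$ containing $s_0$ and convex on $[s_1,1]$. It is therefore enough to check $s=1$. There the claim reads $p^{2-p}(p-1)^{p-1}\le1$. By the arithmetic--geometric mean inequality, the left side is at most $p(2-p)+(p-1)^2=1$.
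\end{proof}

\section{The obstacle set-up}\label{sec:obstacle}

In this section $(P_t)$ is admissible. We call $g$ a \emph{sign} of $u$ if $|g|\le1$ a.e. and $g=u/|u|$ a.e. on $\{u\ne0\}$.

\subsection{The decomposition}
The following is a vector-valued version of the decomposition of \cite{OSS}. Since $A$ need not be symmetric, we construct it by penalization, in the manner of Brezis and Strauss \cite{BS}.

\begin{proposition}\label{prop:obstacle}
Let $\eps>0$ and $f\in L^1\cap L^2(X;H)$. There are $u\in\Dom A\cap L^1$ and a sign $g\in L^2$ of $u$ such that
\[
f=g+(\eps+A)u .
\]
\end{proposition}

\begin{proof}
For $\delta>0$ and $z\in H$, let $\Gamma_\delta(z)=(1-\delta/|z|)_+z$, with $\Gamma_\delta(0)=0$. This is the identity minus the projection onto the ball of radius $\delta$, so it is $1$-Lipschitz. By \eqref{res}, the map
\[
u\longmapsto(\eps+\delta^{-1}+A)^{-1}\big(f+\delta^{-1}\Gamma_\delta(u)\big)
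\]
has Lipschitz constant at most $(1+\eps\delta)^{-1}$ on the Banach space $L^1\cap L^2$. Its fixed point $u_\delta\in\Dom A$ satisfies
\begin{equation}\label{pen}
(\eps+A)u_\delta+g_\delta=f,\qquad g_\delta=\frac{u_\delta}{\max\{|u_\delta|,\delta\}} .
\end{equation}
We have $|\Gamma_\delta(u_\delta)|=|u_\delta|-\delta|g_\delta|$, so \eqref{res} also gives
\[
(\eps+\delta^{-1})\|u_\delta\|_1\le\|f\|_1+\delta^{-1}\|u_\delta\|_1-\|g_\delta\|_1 .
\]
Since $|g_\delta|\le1$, it follows that
\begin{equation}\label{apriori}
\eps\|u_\delta\|_1+\|g_\delta\|_2^2\le\|f\|_1 .
\end{equation}

Next, $g_\delta$ is a sign of $v_\delta=\Gamma_\delta(u_\delta)=u_\delta-\delta g_\delta$. Hence $\re\langle g_\delta-g_{\delta'},v_\delta-v_{\delta'}\rangle\ge0$ pointwise. By accretivity, \eqref{pen} and \eqref{apriori},
\begin{align*}
\eps\|u_\delta-u_{\delta'}\|_2^2
&\le-\re\int\langle g_\delta-g_{\delta'},u_\delta-u_{\delta'}\rangle\\
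&\le-\re\int\langle g_\delta-g_{\delta'},\delta g_\delta-\delta'g_{\delta'}\rangle
\le2(\delta+\delta')\|f\|_1 .
\end{align*}
So $u_\delta$ converges in $L^2$ to some $u$ as $\delta\to0$. Choose a sequence along which $u_\delta\to u$ a.e. and $g_\delta\to g$ weakly in $L^2$. Passing to the weak limit in $u_\delta=(\eps+A)^{-1}(f-g_\delta)$ gives $u\in\Dom A$ and the required equation.

Fatou's lemma and \eqref{apriori} give $u\in L^1$. The constraint $|g|\le1$ is preserved by weak limits. Finally, $g_\delta\to u/|u|$ a.e. on $\{u\ne0\}$, so $g=u/|u|$ there.
\end{proof}

\subsection{Kato's inequality and its remainder}
A \emph{majorant} of $u\in L^1\cap L^2$ is a family of functions $(h_t)_{t>0}$ such that
\[
|P_tu|\le h_t,\qquad\int h_t\le\int|u| .
\]
One may always take $h_t=|P_tu|$. For a L\'evy process one may also take $h_t=P_t|u|$. The next lemma is an integrated form of Kato's inequality \cite{Kato} in which the remainder is kept.

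\begin{lemma}\label{lem:kato}
Let $u\in\Dom A\cap L^1$, let $g\in L^2$ be a sign of $u$, and let $(h_t)$ be a majorant of $u$. Then
\[
\re\int\langle g,Au\rangle\ \ge\ \limsup_{t\downarrow0}\frac1t\int(1-|g|)\,h_t\ \ge\ 0 .
\]
\end{lemma}

\begin{proof}
Since $\langle g,u\rangle=|u|$,
\[
\re\int\langle g,u-P_tu\rangle\ge\int|u|-\int|g|\,h_t\ge\int(1-|g|)\,h_t .
\]
Divide by $t$, and use that $t^{-1}(u-P_tu)\to Au$ in $L^2$.
\end{proof}

\section{Local operators and the Beurling--Ahlfors transform}\label{sec:local}

In this section and the next, $(P_t)$ is admissible and $D:\Dom A\to L^2(X;K)$ is a linear map satisfying
\begin{equation}\label{L2}
\|Du\|_2\le\|Au\|_2,\qquad u\in\Dom A .
\end{equation}
By \eqref{accr}, $T_\eps=D(\eps+A)^{-1}$ is a contraction for each $\eps>0$. If $f=g+(\eps+A)u$ as in Proposition \ref{prop:obstacle}, then $T_\eps f=T_\eps g+Du$. Moreover $\langle g,f\rangle=|g|^2+\eps|u|+\langle g,Au\rangle$, and therefore
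\begin{equation}\label{energy}
\int\Big(|T_\eps g|^2+|g|^2-2\re\langle g,f\rangle\Big)\le-2\re\int\langle g,Au\rangle .
\end{equation}

\subsection{The estimate without a defect}

\begin{proposition}\label{prop:local}
Suppose that $Du=0$ a.e. on $\{u=0\}$ for every $u\in\Dom A$. Then $T_\eps$ has the Bellman property.
\end{proposition}

\begin{proof}
Let $f\in L^1\cap L^2$ and decompose it as above. On $\{u\ne0\}$ we have $|g|=1$, and the first bound in \eqref{two} gives
\[
\B(f,T_\eps f)\le1-2|f|\le|g|^2-2\re\langle g,f\rangle .
\]
On $\{u=0\}$ we have $T_\eps f=T_\eps g$. The second bound in \eqref{two}, with $c=|g|$ in the definition of $\eta$, gives
\[
\B(f,T_\eps f)\le|T_\eps g|^2+|g|^2-2\re\langle g,f\rangle .
\]
Thus the last inequality holds a.e. on $X$. Integrate it, and apply \eqref{energy} and Lemma \ref{lem:kato}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Corollary \ref{corB}]
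Take $A=-\Delta$ on $L^2(\R^2;\C)$ and $D=-(\partial_1-i\partial_2)^2$. Then $\Dom A=W^{2,2}$. Plancherel's theorem gives \eqref{L2}, and \eqref{zero} gives the hypothesis of Proposition \ref{prop:local}. The symbol of $T_\eps$ is $(\xi_1-i\xi_2)^2/(\eps+|\xi|^2)$, so $T_\eps\to S$ strongly as $\eps\to0$. Hence $S$ has the Bellman property.

Lemma \ref{lem:norms} gives the weak type bound and the $L^p$ bound for $p\le2$. Since $S^*f=\overline{S\bar f}$, the range $p>2$ follows by duality.
\end{proof}

\subsection{The failure of locality}
Suppose that $D$ has the symbol \eqref{num} and $u\in W^{2,2}$. At almost every zero $x$ of $u$, we shall see that
\[
Du(x)=-\int\phi(y)\,u(x+y)\,\nu(dy).
\]
This need not vanish, so $T_\eps f$ and $T_\eps g$ differ on the contact set and the preceding proof breaks down. However, that proof discarded the remainder in Lemma \ref{lem:kato}, which involves the same jumps. We now compare the two quantities.

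\section{Bellman function estimates in the presence of jumps}\label{sec:jumps}

\begin{definition}
We say that $D$ is \emph{subordinate to the jumps of $A$} if every $u\in\Dom A\cap L^1$ has a majorant $(h_t)$ such that
\begin{equation}\label{sub}
\int\rho\,|Du|\le\limsup_{t\downarrow0}\frac1t\int\rho\,h_t
\end{equation}
for all nonnegative $\rho\in L^2$ which vanish a.e. on $\{u\ne0\}$.
\end{definition}

\begin{theorem}\label{thm:main}
If $D$ satisfies \eqref{L2} and is subordinate to the jumps of $A$, then $T_\eps=D(\eps+A)^{-1}$ has the Bellman property for every $\eps>0$.
\end{theorem}

The proof requires one deterministic estimate, which we establish first.

\subsection{The finite-difference inequality}

\begin{lemma}\label{lem:fd}
Let $z,g\in H$ and $w,v\in K$, with $|g|\le1$. Then
\[
\B(z,w)\le|v|^2+|g|^2-2\re\langle g,z\rangle+2(1-|g|)\,|w-v| .
\]
\end{lemma}

\begin{proof}
Write $r=|z|$, $c=|g|$ and $\beta=|w-v|$, and put $s=\min\{|w|,(1-r)_+\}$. Then $|v|\ge(s-\beta)_+$ and $\re\langle g,z\rangle\le cr$. By \eqref{split}, it suffices to prove
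\begin{equation}\label{scalar}
s^2-(s-\beta)_+^2\le\big(\eta(r)-2cr+c^2\big)+2(1-c)\beta .
\end{equation}
If $r\ge1$, then $s=0$, while both terms on the right are nonnegative.

If $r<1$, the first term on the right equals $(c-r)^2$. Let $\beta_0=\min\{\beta,s\}$. Using $s\le1-r$, we get
\begin{align*}
s^2-(s-\beta)_+^2=2s\beta_0-\beta_0^2
&\le2(1-c)\beta_0+2(c-r)\beta_0-\beta_0^2\\
&\le2(1-c)\beta+(c-r)^2 .
\end{align*}
This is \eqref{scalar}.
\end{proof}

\subsection{The compensation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f\in L^1\cap L^2$, and let $u,g$ be given by Proposition \ref{prop:obstacle}. Apply Lemma \ref{lem:fd} pointwise with $z=f$, $w=T_\eps f$ and $v=T_\eps g$, so that $w-v=Du$. Integrating and using \eqref{energy}, we obtain
\[
\int\B(f,T_\eps f)\le\mathscr C+\mathscr J,
\qquad
\mathscr C=2\int(1-|g|)\,|Du|,
\qquad
\mathscr J=-2\re\int\langle g,Au\rangle .
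\]
Let $E$ be a set of finite measure. The function $\rho=(1-|g|)\ind_E$ belongs to $L^2$ and vanishes on $\{u\ne0\}$. By \eqref{sub} and Lemma \ref{lem:kato},
\[
\int_E(1-|g|)\,|Du|\le\limsup_{t\downarrow0}\frac1t\int(1-|g|)\,h_t\le\re\int\langle g,Au\rangle .
\]
Letting $E$ increase to $X$ gives $\mathscr C+\mathscr J\le0$.
\end{proof}

\subsection{L\'evy multipliers}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thmA}]
Fix $\eps>0$, and let $(X_t)$ be the L\'evy process with exponent $\psi_\eps(\xi)=\psi(\xi)+\eps|\xi|^2$. Its L\'evy measure is still $\nu$. Let $A$ and $D$ have symbols $\psi_\eps$ and $N$. Since $\re\psi\ge0$,
\[
\|N(\xi)\|\le|\psi(\xi)|\le|\psi_\eps(\xi)|,
\qquad
\eps|\xi|^2\le|\psi_\eps(\xi)|\le C(1+|\xi|^2).
\]
Thus \eqref{L2} holds and $\Dom A=W^{2,2}(\R^d;H)$. For $u$ in this space,
\[
Du(x)=Q(-i\nabla)u(x)+\int\phi(y)\big[u(x)-u(x+y)+\ind_{\{|y|\le1\}}\,y\cdot\nabla u(x)\big]\nu(dy).
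\]
The bracket has $L^2(dx)$ norm at most $C\min\{1,|y|^2\}\|u\|_{W^{2,2}}$, so the integral converges absolutely for a.e. $x$. By \eqref{zero}, all the local terms vanish a.e. on $\{u=0\}$. Hence
\[
|Du(x)|\le\int|u(x+y)|\,\nu(dy)\qquad\text{for a.e. }x\in\{u=0\}.
\]

Let $\rho$ be as in \eqref{sub}, and set $k(y)=\int\rho(x)|u(x+y)|\,dx$. This function is nonnegative, and it is continuous because $\rho,u\in L^2$. By \eqref{vague},
\[
\int\rho\,|Du|\le\int k\,d\nu\le\liminf_{t\downarrow0}\frac1t\,\E\,k(X_t)=\liminf_{t\downarrow0}\frac1t\int\rho\,P_t|u| .
\]
So \eqref{sub} holds with $h_t=P_t|u|$. By Theorem \ref{thm:main}, the multiplier with symbol $N/(\eps+\psi_\eps)$ has the Bellman property. These symbols converge boundedly to $m$ as $\eps\to0$, so $T_m$ has the Bellman property too. Lemma \ref{lem:norms} gives the weak type bound and the range $p\le2$.

The adjoint of $T_m$ has symbol $N^*/\overline\psi$. Here $\overline{\psi}$ is the exponent of the reflected process. The symbol $N^*$ is of the form \eqref{num} for the reflected L\'evy measure, with density $\phi(-y)^*$. The adjoint therefore satisfies the same hypotheses, and duality gives the range $p>2$.
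\end{proof}

\begin{remark}
Matrix symbols give further examples with $\psi=|\xi|^2$. The bound $p^*-1$ holds in every dimension for the Beurling--Ahlfors operator on differential forms, as conjectured in \cite{IM}. It also holds for $\nabla^2\Delta^{-1}$ with the Hilbert--Schmidt norm.

Taking $\nu$ on the unit vectors of $\mathbb Z^d$ gives the weak type constant $2$ for the lattice operators $\sum_j\alpha_jR_j^2$ with $|\alpha_j|\le1$. The full lattice Beurling--Ahlfors operator of \cite{DP} is not covered, since its stencil contains diagonal steps which are not jumps of the walk.
\end{remark}

\subsection{Maximal regularity}
We prove a statement that also covers nonsymmetric semigroups. Assume that, for some $M\ge1$,
\begin{equation}\label{cayley}
\|(i\tau-A)v\|_2\le M\|(i\tau+A)v\|_2,\qquad\tau\in\R,\ v\in\Dom A .
\end{equation}
This holds for some $M$ whenever $(P_t)$ is bounded analytic on $L^2$. It holds with $M=1$ if $A$ is self-adjoint, since then both norms equal $(\tau^2\|v\|_2^2+\|Av\|_2^2)^{1/2}$.

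\begin{theorem}\label{thm:mr}
Let $(P_t)$ be admissible and satisfy \eqref{cayley}. Let $f\in L^2((0,\infty)\times X;H)$ and $u(t)=\int_0^tP_{t-s}f(s)\,ds$. Then, for $\lambda>0$ and $1<p\le2$,
\[
\lambda\,(dt\otimes\mu)\big\{\max(|u'|,|Au|)>\lambda\big\}\le M\|f\|_1,
\qquad
\|u'-Au\|_p\le M(p^*-1)\|f\|_p .
\]
If $A$ is self-adjoint, the second estimate holds for all $1<p<\infty$.
\end{theorem}

\begin{proof}
The semigroup $\mathcal P_sv(t)=P_s\big(v(t-s)\big)$ is admissible on $\R\times X$. Denote its generator by $-\mathcal A$. After a Fourier transform in $t$, the resolvent $(\eps+\mathcal A)^{-1}$ acts as $(\eps+i\tau+A)^{-1}$. So for $v\in\Dom\mathcal A$ we have $\widehat{\mathcal Av}=(i\tau+A)\widehat v$, and \eqref{cayley} shows that $(i\tau-A)\widehat v\in L^2$. Consequently $v'$ and $Av$ belong to $L^2$, $\mathcal Av=v'+Av$, and
\[
Dv=M^{-1}(v'-Av)
\]
satisfies $\|Dv\|_2\le\|\mathcal Av\|_2$.

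Let $Z=\{v=0\}$. For a.e. $x$ the function $v(\cdot,x)$ lies in $W^{1,2}(\R;H)$, so $v'=0$ a.e. on $Z$. Therefore $|Dv|\le|\mathcal Av|$ a.e. on $Z$. On the other hand, $s^{-1}\ind_Z\mathcal P_sv\to-\ind_Z\mathcal Av$ in $L^2$ as $s\downarrow0$. For nonnegative $\rho\in L^2$ vanishing off $Z$, this gives
\[
\int\rho\,|Dv|\le\int\rho\,|\mathcal Av|=\lim_{s\downarrow0}\frac1s\int\rho\,|\mathcal P_sv| ,
\]
with integrals over $\R\times X$. Thus $D$ is subordinate to the jumps of $\mathcal A$, and Lemma \ref{lem:norms} applies to $T_\eps=D(\eps+\mathcal A)^{-1}$. If $A$ is self-adjoint, then $T_\eps^*$ is $T_\eps$ conjugated by the reflection $t\mapsto-t$. In that case duality extends the $L^p$ bound to $p>2$.

Extend $f$ and $u$ by zero to $t\le0$, and put $f_\eps=e^{-\eps t}f$. The Laplace formula for the resolvent gives $(\eps+\mathcal A)^{-1}f_\eps=e^{-\eps t}u$. It follows that $u'+Au=f$, and that
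\[
T_\eps f_\eps=M^{-1}e^{-\eps t}(u'-Au-\eps u)\longrightarrow M^{-1}(u'-Au)\quad\text{a.e. as }\eps\to0 .
\]
Since $|f_\eps|\le|f|$, Fatou's lemma gives the $L^p$ estimate, and also
\[
\lambda\,(dt\otimes\mu)\big\{|f|+M^{-1}|u'-Au|>\lambda\big\}\le2\|f\|_1 .
\]
To conclude, note that
\[
2\max(|u'|,|Au|)\le|f|+|u'-Au|\le M\big(|f|+M^{-1}|u'-Au|\big).\qedhere
\]
\end{proof}

The case $M=1$ gives the upper bounds in Theorem \ref{thmC}.

\subsection{Imaginary powers}
The operators $A^{is}$ are bounded on $L^p$ for $1<p<\infty$ by the theorems of Stein \cite{Stein} and Cowling \cite{Cow}. Applying Theorem \ref{thm:main} to the Poisson semigroup gives the endpoint. We define $A^{is}$ to be zero on $\ker A$.

\begin{corollary}\label{cor:imag}
For every symmetric contraction semigroup, every $s\in\R$ and every $f\in L^2$,
\[
\lambda\,\mu\{|A^{is}f|>\lambda\}\le2\sqrt{(1+4s^2)\cosh\pi s}\ \|f\|_1,\qquad\lambda>0 .
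\]
\end{corollary}

\begin{proof}
Let $\sigma(dt)=(2\sqrt\pi)^{-1}t^{-3/2}dt$, so that $\sqrt x=\int_0^\infty(1-e^{-tx})\,\sigma(dt)$. For a scalar function $\phi$ with $|\phi|\le1$, set
\[
m(x)=x^{-1/2}\int_0^\infty(1-e^{-tx})\,\phi(t)\,\sigma(dt),\qquad m(0)=0 .
\]
Then $|m|\le1$. We claim that $m(A)$ has the Bellman property. By passing to a strong limit, we may assume that $\phi$ vanishes near $0$.

The semigroup $e^{-r\sqrt A}=r\int_0^\infty e^{-r^2/4t}P_t\,\sigma(dt)$ is admissible, and
\[
h_r=r\int_0^\infty e^{-r^2/4t}\,|P_tu|\,\sigma(dt)
\]
is a majorant of $u$ for it. The operator $D=m(A)\sqrt A$ satisfies $\|Du\|_2\le\|\sqrt Au\|_2$ and $Du=\int_0^\infty(u-P_tu)\phi(t)\,\sigma(dt)$. If $\rho\ge0$ vanishes on $\{u\ne0\}$, monotone convergence gives
\[
\int\rho\,|Du|\le\int_0^\infty\!\!\int\rho\,|P_tu|\,d\mu\,\sigma(dt)=\lim_{r\downarrow0}\frac1r\int\rho\,h_r .
\]
So Theorem \ref{thm:main} applies to $D(\eps+\sqrt A)^{-1}$, which tends strongly to $m(A)$. This proves the claim.

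For $\phi(t)=t^{-is}$ we have
\[
m(x)=\frac{\Gamma(\frac12-is)}{\sqrt\pi\,(1+2is)}\,x^{is}.
\]
Since $|\Gamma(\frac12-is)|^2=\pi/\cosh\pi s$, Lemma \ref{lem:norms} finishes the proof.
\end{proof}

\section{Sharpness of the constants}\label{sec:sharp}

The lower bounds follow from Bourgain's transference argument \cite{Bou}, as used in \cite{GMS}.

\begin{lemma}\label{lem:sharp}
Let $m:\R^2\to\C$ be bounded and continuous away from the origin. Suppose that $m(\xi)\to1$ as $|\xi_1|\to\infty$ with $\xi_2$ fixed, and that $m(\xi)\to-1$ as $|\xi_2|\to\infty$ with $\xi_1$ fixed. Then
\[
\|T_m\|_{L^p\to L^p}\ge p^*-1,\qquad\|T_m\|_{L^1\to L^{1,\infty}}\ge2 .
\]
Both bounds can be tested on bounded functions supported in squares $[0,R]^2$.
\end{lemma}

\begin{proof}
Let $d_1,\dots,d_n$ be bounded functions on $\T^n$ such that $d_k$ depends only on $\theta_1,\dots,\theta_k$ and has mean zero in $\theta_k$. Given signs $\epsilon_k$, put $F=\sum d_k$ and $G=\sum\epsilon_kd_k$. We show that each of the two estimates for $T_m$ implies the same estimate for the pair $(F,G)$. By Fej\'er approximation, we may assume that the $d_k$ are trigonometric polynomials.

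Let $b_k=(1,0)$ if $\epsilon_k=1$, and $b_k=(0,1)$ otherwise. Given positive integers $l_k$, define
\[
\pi(x)=(l_k\,b_k\cdot x)_{k\le n},\qquad\omega(j)=\sum_kj_kl_kb_k,\qquad x\in\R^2,\ j\in\mathbb Z^n .
\]
Each frequency $j$ of $d_k$ has $j_k\ne0$ and $j_{k+1}=\dots=j_n=0$. We can therefore choose $l_1,l_2,\dots$ successively so large that $\omega(j)\neq0$ and $m(\omega(j))$ is as close to $\epsilon_k$ as we wish. Then
\[
\widetilde G(\theta)=\sum_j\widehat F(j)\,m(\omega(j))\,e^{ij\cdot\theta}
\]
is uniformly close to $G$.

Let $f_\theta(x)=\ind_{[0,R]^2}(x)F(\theta+\pi(x))$. By Plancherel's theorem and the continuity of $m$ at each $\omega(j)$,
\[
\big\|T_mf_\theta-\ind_{[0,R]^2}\,\widetilde G(\theta+\pi(\cdot))\big\|_2=o(R)\qquad(R\to\infty),
\]
uniformly in $\theta$. Equip $[0,R]^2\times\T^n$ with normalized Lebesgue measure. Then $f_\theta(x)$ has the law of $F$, and the law of $T_mf_\theta(x)$ converges to that of $\widetilde G$. Moments and measures of open level sets are lower semicontinuous under this convergence. Integrating the estimates for $T_m$ over $\theta$, and letting $R\to\infty$ and then $\widetilde G\to G$, we obtain
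\[
\|G\|_p\le\|T_m\|_{L^p\to L^p}\|F\|_p,
\qquad
\lambda\,|\{|G|>\lambda\}|\le\|T_m\|_{L^1\to L^{1,\infty}}\|F\|_1 .
\]

The supremum of $\|G\|_p/\|F\|_p$ over real Paley--Walsh martingales and deterministic signs is $p^*-1$; see \cite{Bur84} and \cite[Chapter 4]{HNVW}. This gives the first bound.

For the second, let $d_1=r(\theta_1)$ take the values $\pm1$ with equal probability. Let $d_2=r(\theta_1)q(\theta_2)$, where $q=3$ with probability $\frac14$ and $q=-1$ otherwise. With $\epsilon_1=1$ and $\epsilon_2=-1$, we have $\|F\|_1=1$ and $|G|\equiv2$.
\end{proof}

\begin{proof}[Completion of the proofs of Theorems \ref{thmA} and \ref{thmC} and Corollary \ref{corB}]
Lemma \ref{lem:sharp} applies to each of the symbols
\[
\frac{|\xi_1|^\alpha-|\xi_2|^\alpha}{|\xi_1|^\alpha+|\xi_2|^\alpha}\quad(0<\alpha<2),
\qquad
\frac{(\xi_1-i\xi_2)^2}{|\xi|^2},
\qquad
\frac{i\xi_1-\xi_2^2}{i\xi_1+\xi_2^2}.
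\]
The first is a symmetric pure jump symbol as in Theorem \ref{thmA}, with $\nu$ carried by the two axes and $\phi=\pm1$. The second is the symbol of $S$.

The third is the symbol of $f\mapsto u'-Au$ for the heat equation on the line, with $\xi_1$ dual to time. Indeed, in the proof of Theorem \ref{thm:mr}, $T_\eps f_\eps$ converges in $L^2$ to this multiplier applied to $f$. Since $|u'-Au|\le2\max(|u'|,|Au|)$, the lower bound $2$ shows that the constant $1$ in Theorem \ref{thmC} cannot be reduced.
\end{proof}

\section*{AI disclosure}
This paper, including its proofs, was written by an AI system.

\begin{thebibliography}{99}

\bibitem{AIPS} K. Astala, T. Iwaniec, I. Prause and E. Saksman, \emph{Burkholder integrals, Morrey's problem and quasiconformal mappings}, J. Amer. Math. Soc. \textbf{25} (2012), 507--531.

\bibitem{BMS} A. Baernstein II and S. Montgomery-Smith, \emph{Some conjectures about integral means of $\partial f$ and $\bar\partial f$}, Complex Analysis and Differential Equations (Uppsala, 1997), Uppsala Univ., 1999, 92--109.

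\bibitem{BBB} R. Ba\~nuelos, A. Bielaszewski and K. Bogdan, \emph{Fourier multipliers for non-symmetric L\'evy processes}, Banach Center Publ. \textbf{95} (2011), 9--25.

\bibitem{BB} R. Ba\~nuelos and K. Bogdan, \emph{L\'evy processes and Fourier multipliers}, J. Funct. Anal. \textbf{250} (2007), 197--213.

\bibitem{BHV} R. Ba\~nuelos, M. Hormozi and A. Volberg, \emph{On the sharp weak-type inequality for Riesz transforms}, arXiv:2611.11788.

\bibitem{BJ} R. Ba\~nuelos and P. Janakiraman, \emph{$L^p$-bounds for the Beurling--Ahlfors transform}, Trans. Amer. Math. Soc. \textbf{360} (2008), 3603--3612.

\bibitem{BMH} R. Ba\~nuelos and P. J. M\'endez-Hern\'andez, \emph{Space-time Brownian motion and the Beurling--Ahlfors transform}, Indiana Univ. Math. J. \textbf{52} (2003), 981--990.

\bibitem{BW} R. Ba\~nuelos and G. Wang, \emph{Sharp inequalities for martingales with applications to the Beurling--Ahlfors and Riesz transforms}, Duke Math. J. \textbf{80} (1995), 575--600.

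\bibitem{BJV} A. Borichev, P. Janakiraman and A. Volberg, \emph{Subordination by conformal martingales in $L^p$ and zeros of Laguerre polynomials}, Duke Math. J. \textbf{162} (2013), 889--924.

\bibitem{Bou} J. Bourgain, \emph{Some remarks on Banach spaces in which martingale difference sequences are unconditional}, Ark. Mat. \textbf{21} (1983), 163--168.

\bibitem{BS} H. Brezis and W. A. Strauss, \emph{Semi-linear second-order elliptic equations in $L^1$}, J. Math. Soc. Japan \textbf{25} (1973), 565--590.

\bibitem{Bur84} D. L. Burkholder, \emph{Boundary value problems and sharp inequalities for martingale transforms}, Ann. Probab. \textbf{12} (1984), 647--702.

\bibitem{Bur91} D. L. Burkholder, \emph{Explorations in martingale theory and its applications}, Lecture Notes in Math. \textbf{1464}, Springer, 1991, 1--66.

\bibitem{CD} T. Coulhon and X. T. Duong, \emph{Maximal regularity and kernel bounds: observations on a theorem by Hieber and Pr\"uss}, Adv. Differential Equations \textbf{5} (2000), 343--368.

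\bibitem{Cow} M. Cowling, \emph{Harmonic analysis on semigroups}, Ann. of Math. \textbf{117} (1983), 267--283.

\bibitem{DE} F. D'Emilio, \emph{Predictable subordination, sharp martingale inequalities and applications}, arXiv:2609.12238.

\bibitem{DW} F. D'Emilio and B. D. Wick, \emph{Martingale transforms and compensated Bellman estimates for Dunkl Riesz transforms}, arXiv:2609.12117.

\bibitem{DP} K. Domelevo and S. Petermichl, \emph{The sharp $L^p$ bound for the imaginary part of the Beurling--Ahlfors operator on the lattice}, arXiv:2609.13573.

\bibitem{DK} H. Dong and D. Kim, \emph{On $L_p$-estimates for a class of non-local elliptic equations}, J. Funct. Anal. \textbf{262} (2012), 1166--1199.

\bibitem{GMS} S. Geiss, S. Montgomery-Smith and E. Saksman, \emph{On singular integral and martingale transforms}, Trans. Amer. Math. Soc. \textbf{362} (2010), 553--575.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

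\bibitem{HP} M. Hieber and J. Pr\"uss, \emph{Heat kernels and maximal $L^p$--$L^q$ estimates for parabolic evolution equations}, Comm. Partial Differential Equations \textbf{22} (1997), 1647--1669.

\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis, \emph{Analysis in Banach Spaces, Vol. I}, Springer, 2016.

\bibitem{Iw} T. Iwaniec, \emph{Extremal inequalities in Sobolev spaces and quasiconformal mappings}, Z. Anal. Anwendungen \textbf{1} (1982), 1--16.

\bibitem{IM} T. Iwaniec and G. Martin, \emph{Quasiregular mappings in even dimensions}, Acta Math. \textbf{170} (1993), 29--81.

\bibitem{Kato} T. Kato, \emph{Schr\"odinger operators with singular potentials}, Israel J. Math. \textbf{13} (1972), 135--148.

\bibitem{Lam} D. Lamberton, \emph{\'Equations d'\'evolution lin\'eaires associ\'ees \`a des semi-groupes de contractions dans les espaces $L^p$}, J. Funct. Anal. \textbf{72} (1987), 252--262.

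\bibitem{Leh} O. Lehto, \emph{Remarks on the integrability of the derivatives of quasiconformal mappings}, Ann. Acad. Sci. Fenn. Ser. A I \textbf{371} (1965).

\bibitem{NV} F. Nazarov and A. Volberg, \emph{Heating of the Ahlfors--Beurling operator, and estimates of its norm}, St. Petersburg Math. J. \textbf{15} (2004), 563--573.

\bibitem{OSS} Y. Ouyang, D. Spector and C. B. Stockdale, \emph{A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$}, arXiv:2608.18068.

\bibitem{Sato} K. Sato, \emph{L\'evy Processes and Infinitely Divisible Distributions}, Cambridge Univ. Press, 1999.

\bibitem{Stein} E. M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Princeton Univ. Press, 1970.

\bibitem{Wang} Z. Wang, \emph{Endpoint Riesz transforms on normalized graphs}, arXiv:2609.28531.

\end{thebibliography}
\end{document}
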